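\documentclass[a4paper,10pt]{article}

\usepackage[english]{babel}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\def\Qset{\mathbf{Q}}
\def\Zset{\mathbf{Z}}
\def\Fset{\mathbf{F}}
\def\Pset{\mathbf{P}}
\def\fl{\mathfrak{l}}
\def\fq{\mathfrak{q}}
\def\cS{\mathcal{S}}
\def\cE{\mathcal{E}}
\def\cD{\mathcal{D}}
\def\cP{\mathcal{P}}

\def\pf{{\it Proof. }}
\def\rmk{{\it Remark. }}
\def\fin{\hfill$\square$\medskip}

\title{The Fermat-type equation $x^5+y^5=dz^p$\\ with an arbitrary coefficient}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $d\ge 3$ be an integer with no prime factor congruent to $1$ modulo $5$. We prove that $x^5+y^5=dz^p$ has no non-trivial primitive solution once the prime $p$ is large enough. More generally, let $d$ be any positive integer which is not a sum of two coprime fifth powers, an obviously necessary condition. We show that there is no such solution for a set of primes $p$ of positive density and, using a recent bilinear estimate for shifted primes, for a set of density one. We end with the cases which remain open.
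\end{abstract}

\section{Introduction}

Throughout, $d$ is a positive integer and $p\ge 7$ is a prime. As in the paper of Billerey and Dieulefait~\cite{BD10}, an integer solution $(a,b,c)$ of
\begin{equation}\label{eq:main}
x^5+y^5=dz^p
\end{equation}
is called primitive when $\gcd(a,b)=1$ and non-trivial when $c\neq0$. We write $\cS_d$ for the set of exponents $p$ for which a non-trivial primitive solution exists. If $d=a^5+b^5$ with $a,b$ coprime integers of any sign, then $\cS_d$ contains every $p$, because of the solution $(a,b,1)$. For all other $d$, one expects $\cS_d$ to be finite.

Put $\phi(x,y)=(x^5+y^5)/(x+y)$. The modular method attaches to a non-trivial primitive solution the elliptic curve
\[
E(a,b):\ Y^2=X^3-5(a^2+b^2)X^2+5\phi(a,b)X .
\]
Let $a_q$ be its trace of Frobenius at a prime $q$. Modularity and level lowering give the following statement (\cite[\S3]{Bil07}, \cite[Prop.~1.1]{BD10}).

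\begin{prop}\label{prop:Ribet}
Suppose that $p\nmid d$. There is a newform of weight $2$, trivial character and level dividing $400d$, whose coefficients $a'_q$ have the following properties for all primes $q\nmid 10dp$.
\begin{enumerate}
\item If $q\mid c$, then $p$ divides the norm of $a'_q\pm(q+1)$ for one choice of sign.
\item If $q\nmid c$, then $E(a,b)$ has good reduction at $q$ and $p$ divides the norm of $a'_q-a_q$.
\end{enumerate}
\end{prop}

By eliminating the newforms one at a time, Billerey and Dieulefait proved that $\cS_d$ is finite for $d=7$, $d=13$ and $d=2^\alpha3^\beta5^\gamma$ with $\alpha\ge2$. Dieulefait and Freitas~\cite{DF14} treated the multiples of $2$ or $3$ with no prime factor $\equiv1\pmod 5$, for $p$ in certain congruence classes. The case $d=3$ was then completely solved by Billerey, Chen, Dieulefait and Freitas~\cite{BCDF19}. For infinitely many $d$ and a positive density of $p$, Freitas and Najman~\cite{FN} excluded the solutions with $2\mid a+b$ or $5\mid a+b$. Kara, Mocanu and \"Ozman~\cite{KMO} dealt with all $d$ prime to $5$, assuming the weak Frey--Mazur and Eichler--Shimura conjectures. Recently, Freitas~\cite{Fre26} solved $x^r+y^r=dz^p$ for large $p$ and infinitely many $d$, for each prime $r\ge11$.

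We prove two results.
\begin{itemize}
\item The set $\cS_d$ is finite for \emph{every} $d\ge3$ with no prime factor $\equiv1\pmod5$ (Theorem~\ref{thm:A}).
\item The set $\cS_d$ has density zero among the primes for \emph{every} $d$ which is not a sum of two coprime fifth powers (Theorem~\ref{thm:B}).
\end{itemize}
The first covers all the coefficients of~\cite{BD10}, although without their small numerical bounds on $p$. The second also applies when there is a modular obstruction in the sense of~\cite[\S4]{BD10}, as for $d=11$. Its proof uses one estimate from the preprint~\cite{OAI26}, which we quote as Theorem~\ref{thm:II}. Without that estimate, we still prove that the complement of $\cS_d$ has positive lower density. Thus, by published results alone, (\ref{eq:main}) has a non-trivial primitive solution for all large $p$ if and only if $d$ is a sum of two coprime fifth powers.

\section{Description of the method}\label{s:method}

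Let $\zeta=e^{2i\pi/5}$, $M=\Qset(\zeta)$ and $K=\Qset(\sqrt5)$. The number $\omega=\zeta+\zeta^{-1}$ is a unit of $K$. For $0\le j\le4$, consider the linear form
\[
\alpha_j(x,y)=\zeta^jx+\zeta^{-j}y .
\]
We have $\alpha_0=x+y$, $\alpha_1\alpha_2\alpha_3\alpha_4=\phi$ and $\alpha_1+\alpha_4=\omega\alpha_0$. The zeros of these five forms in $\Pset^1$ will be called the \emph{cusps}.

At a pair $(a,b)$ of coprime integers, the $\alpha_j$ are pairwise coprime outside $5$. So, if a prime $\fq\nmid5$ of $M$ divides $\alpha_1$, its image by a non-trivial automorphism of $M$ does not. In particular, the primes $q\ne5$ dividing $\phi(a,b)$ are $\equiv1\pmod5$. The valuation of $\alpha_1$ at $1-\zeta$, which is that of $\phi(a,b)$ at $5$, equals $1$ if $5\mid a+b$ and $0$ otherwise.

For the first theorem, we use a Frey curve over $K$ whose $2$-torsion field is $M$. Level lowering leads to a second curve with the same property. Its Legendre parameter turns out to be a unit all of whose conjugates have absolute value $1$, hence a root of unity. This replaces the computation of newforms of a level depending on $d$.

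For the second theorem, we reduce modulo primes $\ell=kp+1$, as in \cite[\S4]{BD10}. A solution gives a point of $\Pset^1(\Fset_\ell)$ at which three fixed rational functions take values of order dividing $k$. We show that few primes $\ell$ allow this with $k$ small, and we vary $p$ and $\ell$ together. This way of counting goes back to Adleman, Heath-Brown and Fouvry~\cite{AHB85,Fou85}.

Both proofs rely on the next two lemmas.

\begin{lem}\label{lem:four}
An elliptic curve $Y^2=X(X^2+AX+B)$ over a finite field of odd characteristic has an even number of points. This number is divisible by $4$ if and only if $B$ or $A^2-4B$ is a square.
\end{lem}
\pf If $A^2-4B$ is a square, the $2$-torsion is rational. If $B$ is a square, the same holds for the quotient by $(0,0)$, which is $Y^2=X(X^2-2AX+A^2-4B)$. Otherwise $(0,0)$ is the only rational point of order $2$, and its halves, which satisfy $X^2=B$, are not rational.\fin

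\begin{lem}\label{lem:c}
Let $(a,b,c)$ be a non-trivial primitive solution of~(\ref{eq:main}).
\begin{enumerate}
\item Let $q\nmid10d$ be a prime. If $p$ is large in terms of $d$ and $q$, then $q\nmid c$.
\item If $p$ is large in terms of $d$, then $dc$ has no prime factor $\ell\le p^2/5$ such that $\ell\equiv1\pmod p$ and $\ell\equiv11\pmod{20}$.
\end{enumerate}
\end{lem}
\pf Only finitely many newforms can occur in Prop.~\ref{prop:Ribet}. The first assertion follows, since $\lvert a'_q\rvert\le2\sqrt q<q+1$.

For $E(a,b)$ we have $A^2-4B=5(a+b)^4$. Hence $a_q\equiv q+1\equiv0\pmod4$ at each prime $q\equiv11\pmod{20}$ of good reduction. If a newform has $a'_q\notin4\Zset$ for some prime $q\equiv11\pmod{20}$ not dividing $d$, then Prop.~\ref{prop:Ribet} at $q$ bounds the exponents for which it occurs. For large $p$, we therefore have $\ell>p>d$ and $a'_\ell\in4\Zset$. If $\ell$ divided $c$, then $p$ would divide $a'_\ell\pm2$. But $0<\lvert a'_\ell\pm2\rvert\le2\sqrt\ell+2<p$.\fin

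\section{Applications to the Fermat equation}

\subsection{Case where $d$ has no prime factor $\equiv1\pmod5$}

\begin{thm}\label{thm:A}
Let $d\ge3$ be an integer with no prime factor congruent to $1$ modulo $5$. There is a constant $p_0(d)$ such that $x^5+y^5=dz^p$ has no non-trivial primitive solution for $p>p_0(d)$.
\end{thm}

We shall need the two Frey curves over $K$ introduced in~\cite{DF14}:
\[
F^{\pm}(a,b):\ Y^2=X^3+2(a\pm b)X^2+\kappa_\pm(a^2+\omega ab+b^2)X,
\]
where $\kappa_+=(1+\sqrt5)/2$ and $\kappa_-=(5-3\sqrt5)/10$. These models have good reduction outside $10\phi(a,b)$. The following is \cite[\S4.3, Prop.~4]{BCDF19}. (The condition $\lvert abc\rvert>1$ required there holds because $d\ge3$.)

\begin{prop}\label{prop:BCDF}
Let $d$ be as in Theorem~\ref{thm:A} and let $(a,b,c)$ be a non-trivial primitive solution with $p\ge11$. Up to a quadratic twist unramified outside $2$, the mod~$p$ representation
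\begin{enumerate}
\item of $F^-(a,b)$ is that of $F^-(1,-1)$, if $5\mid a+b$;
\item of $F^+(a,b)$ is that of $F^+(1,0)$ or $F^+(1,1)$, if $5\nmid a+b$.
\end{enumerate}
\end{prop}

\begin{lem}\label{lem:15}
In this situation, if $p$ is large in terms of $d$, then $a+b$ is prime to $15$.
\end{lem}
\pf Suppose that $5\mid a+b$. In the spirit of~\cite{BCDF19,Fre26}, we force an auxiliary prime to divide $a+b$. We take the prime $1301=36^2+5$. It is $\equiv1\pmod5$, so it does not divide $d$, and by Lemma~\ref{lem:c} it does not divide $a^5+b^5$. Let $\fl$ be a prime of $K$ above it.

For a curve $Y^2=X^3+2AX^2+BX$, the quantity $r=B/A^2\in\Pset^1$ depends only on the geometric isomorphism class of the curve together with the point $(0,0)$. Taking the quotient by this point changes $r$ into $1-r$, and $j=64(4-3r)^3/(r^2(1-r))$. For $F^-(a,b)$ one finds
\[
2r-1=\frac{4ab-3a^2-3b^2}{\sqrt5\,(a-b)^2}.
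\]
For $F^-(1,-1)$ this gives $r=r_0=(2-\sqrt5)/4$ and $j=632000+282880\sqrt5$. So this curve has complex multiplication by $\Zset[\sqrt{-5}]$, and its Frobenius at $\fl$ is $\pm36\pm\sqrt{-5}$. By Prop.~\ref{prop:BCDF} and the Hasse bound, the trace of $F^-(a,b)$ at $\fl$ is also $\pm72$.

A curve over $\Fset_{1301}$ of trace $\pm72$ is ordinary, and its Frobenius generates the maximal order $\Zset[\sqrt{-5}]$, of class number $2$. Such curves thus fall into two geometric isomorphism classes. They have $1230$ or $1374$ points, hence only one rational subgroup of order $2$, namely the kernel of the prime ideal above $2$. So at most two values of $r$ occur. These must be $r_0$ and $1-r_0$, which are distinct modulo $\fl$. Therefore $2r-1\equiv\pm\sqrt5/2\pmod\fl$, that is
\[
(a+b)^2(11a^2-18ab+11b^2)\equiv0\pmod{1301}.
\]
The second factor has discriminant $-160$, which is not a square modulo $1301$ because $1301\equiv21\pmod{40}$. Hence $1301\mid a+b$, a contradiction.

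So $5\nmid a+b$. The curve $F^+(a,b)$ has good reduction at the inert prime $3$. This reduction is supersingular exactly when the coefficient of $X^2$ vanishes, that is when $3\mid a+b$. In that case its trace is divisible by $3$, unlike the traces of $F^+(1,0)$ and $F^+(1,1)$. As all three lie in $[-6,6]$, this contradicts Prop.~\ref{prop:BCDF} for $p\ge13$.\fin

{\it Proof of Theorem~\ref{thm:A}.} If $d$ is a power of $2$, the result is contained in \cite[Th.~3.1]{BD10}. Otherwise, let $(a,b,c)$ be a non-trivial primitive solution with $p$ large. By Lemma~\ref{lem:15}, $dc$ is prime to $15$. So $d$ has a prime factor $q\ge7$, and $q$ divides $a+b$. Fix a prime $\fq$ of $K$ above $q$.

Put $\varpi=\zeta-\zeta^{-1}$. Then $\varpi^2$ is an element of $K$ of norm $5$. With $\alpha_j=\alpha_j(a,b)$, consider the curve over $K$
\[
G:\ Y^2=X(X-\varpi\alpha_1)(X+\varpi\alpha_4)=X^3-\varpi^2(a-b)X^2-\varpi^2\alpha_1\alpha_4X .
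\]
It is a Frey curve for the cubic form $\alpha_0\alpha_1\alpha_4$, of the kind used in~\cite{Bil08,BeDa13}. Its discriminant is $16\varpi^6\omega^2(\alpha_0\alpha_1\alpha_4)^2$. Since the $\alpha_j$ are coprime outside $5$, the model is minimal and semistable outside $10$. The valuation of the discriminant is divisible by $p$ at the primes not dividing $10d$. At $\fq$, it is congruent to $2v_q(d)$, hence non-zero, modulo $p$.

The curve $G$ is modular by~\cite{FLHS15}. For $p$ larger than an absolute constant, its mod~$p$ representation is irreducible and level lowering applies (see \cite[\S2]{FS15} for both statements). So this representation arises from a Hilbert newform $g$ over $K$, of parallel weight $2$, whose level is supported on $10d$ and exactly divisible by $\fq$. The form $g$ belongs to a finite set depending only on $d$.

Let $\fl\nmid10d$ be a fixed prime of $K$ and put $n_\fl=N\fl+1-a_\fl(g)$. For large $p$, the curve $G$ has good reduction at $\fl$ by Lemma~\ref{lem:c}. The congruence between $a_\fl(G)$ and $a_\fl(g)$ is then an equality, because their difference has bounded norm. Thus $n_\fl=\#G(\Fset_\fl)$. It follows that each form which violates the following condition occurs for finitely many $p$ only, and we may assume that $g$ satisfies it:
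\begin{equation}\label{eq:adm}
\text{for all }\fl\nmid10d,\quad n_\fl\in2\Zset,\quad\text{and}\quad n_\fl\in4\Zset\ \text{ if $\fl$ splits in $M$.}
\end{equation}
We may also assume that $n_{(3)}=\#G(\Fset_9)$. For $G$, the quantities $B$ and $A^2-4B$ of Lemma~\ref{lem:four} have norms $5\phi(a,b)$ and $5(a+b)^4$. Both norms are $\equiv2\pmod3$, since $3\nmid a+b$. Neither quantity is then a square in $\Fset_9$, so
\begin{equation}\label{eq:three}
n_{(3)}\equiv2\pmod4 .
\end{equation}

By~(\ref{eq:adm}), $g$ has rational eigenvalues. As $\fq$ divides its level exactly, $g$ corresponds to an elliptic curve $C$ over $K$ whose conductor is this level (\cite[\S2]{FS15}). By~(\ref{eq:adm}) and the Chebotarev theorem, the Galois group of $K(C[2])/K$ has no element of order $3$. So $C$ has an equation $Y^2=X(X^2+AX+B)$. By Lemma~\ref{lem:four}, at almost every prime of $M$ of degree one over $K$, either $B$ or $A^2-4B$ is a square. A group is not the union of two proper subgroups, so one of these two numbers is a square in $M$, by Chebotarev again. After a $2$-isogeny if necessary, $C[2]$ is therefore rational over $M$. It is not rational over $K$, by~(\ref{eq:three}). Hence
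\[
C:\ Y^2=X(X-e)(X-\bar e)\qquad\text{with } e\in M\setminus K.
\]
Put $\mu=e/\bar e\neq1$, so that $j(C)=256(\mu^2-\mu+1)^3/(\mu^2(1-\mu)^2)$.

At a prime of $M$ not dividing $10d$, the invariant $j(C)$ is integral, so $\mu$ is a unit. A prime of $M$ dividing $10d$ is fixed by complex conjugation, because its residue characteristic is not $\equiv1\pmod5$. So $\mu$ is a unit there too. All the conjugates of $\mu$ have absolute value $1$, and Kronecker's theorem gives $\mu^{10}=1$. But then $j(C)$ is integral outside $10$, whereas $C$ has multiplicative reduction at $\fq$. This is a contradiction.\fin

\subsection{Case where $d$ is arbitrary}

\begin{thm}\label{thm:B}
Let $d$ be a positive integer which is not of the form $a^5+b^5$ with $a,b$ coprime integers.
\begin{enumerate}
\item The primes $p\notin\cS_d$ have positive lower Dirichlet density.
\item For every $A>0$, we have $\#\{p\le X:\ p\in\cS_d\}\ll_{d,A}X/(\log X)^A$. In particular, $x^5+y^5=dz^p$ has no non-trivial primitive solution for a set of primes $p$ of density one.
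\end{enumerate}
\end{thm}

The first assertion is stated separately because its proof does not use~\cite{OAI26}. Since $1$ and $2$ are excluded, Theorem~\ref{thm:A} allows us to assume in this subsection that $d$ has a prime factor $\equiv1\pmod5$. Implied constants may depend on $d$.

The ring $\Zset[\zeta]$ is principal. Consider the ideals $(1-\zeta)^i\prod\fq^{v_q(d)}$, where $i\in\{0,1\}$ and the product is over any set of primes $\fq$ lying above distinct prime factors $q\equiv1\pmod5$ of $d$. Choose a generator of each, and let $\cD$ be the finite set so obtained. For $\delta\in\cD$, let $\delta_j$ be its image under $\zeta\mapsto\zeta^j$ and let $N$ be its norm. We define three rational functions on $\Pset^1$:
\[
g_1=\frac{\delta_4\alpha_1}{\delta_1\alpha_4},\qquad
g_2=\frac{\delta_3\alpha_2}{\delta_2\alpha_3},\qquad
g_3=\frac{d^4\phi}{N^5\alpha_0^4}.
\]

\begin{lem}\label{lem:kummer}
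If $(a,b,c)$ is a non-trivial primitive solution, then for some $\delta\in\cD$ the three numbers $g_i(a,b)$ are $p$th powers in $M$.
\end{lem}
\pf By \S\ref{s:method}, we have $\alpha_1(a,b)=\delta\eta w^p$ with $\delta\in\cD$, $w\in\Zset[\zeta]$ and $\eta$ a unit. Every unit is a real unit times a $10$th root of unity, and the latter is a $p$th power. So we may take $\eta$ real, and it cancels in $g_1$ and $g_2$. If $n$ is the norm of $w$, then $\phi(a,b)=Nn^p$ and $a+b=dc^p/\phi(a,b)$. Hence $g_3(a,b)=(n^5/c^4)^p$.\fin

The hypothesis on $d$ enters through the next lemma.

\begin{lem}\label{lem:torsion}
Let $\delta\in\cD$. There is no point of $\Pset^1(\overline{\Qset})$ at which $g_1$, $g_2$ and $g_3$ are all roots of unity.
\end{lem}
\pf Let $t$ be such a point; it is not a cusp. We first show that $t$ is unique. Fix a prime factor $q\equiv1\pmod5$ of $d$ and a valuation $v$ of $\overline\Qset$ with $v(q)=1$. Write $t=(x:y)$ with $\min(v(x),v(y))=0$. At most one $\alpha_j(x,y)$ has positive valuation. The valuation of $\phi/\alpha_0^4$ at $t$ is $v(N^5/d^4)$, which equals $v_q(d)$ or $-4v_q(d)$. So there is such an index $j$, and $v(\alpha_j(x,y))=v_q(d)\ge1$. This index can be read off from the valuations of $\alpha_1/\alpha_4$, $\alpha_2/\alpha_3$ and $\phi/\alpha_0^4$, so it depends only on $\delta$ and $v$.

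Let $h$ be one of the functions $\alpha_1/\alpha_4$, $\alpha_2/\alpha_3$ which does not involve $\alpha_j$. Then $h(t)$ is congruent modulo $q$ to the value of $h$ at the zero of $\alpha_j$, and this value is a unit at $v$. If $t'$ is a second point as in the statement, the root of unity $\xi=h(t)/h(t')$ thus satisfies $v(\xi-1)\ge1$. Since $q$ is odd, $\xi=1$. As $h$ has degree $1$, we get $t=t'$.

The automorphism $\zeta\mapsto\zeta^2$ sends $(g_1,g_2,g_3)$ to $(g_2,g_1^{-1},g_3)$. So every Galois conjugate of $t$ over $\Qset$ has the same property as $t$, and $t$ is rational. Write $t=(a:b)$ with $a,b$ coprime integers and $a+b>0$. The positive rational number $g_3(t)$ equals $1$, that is
\[
\frac{\phi(a,b)}{(a+b)^4}=\frac{N}{(d/N)^4}.
\]
Outside $5$, both fractions are in lowest terms. At $5$, the valuations of $\phi(a,b)$ and $N$ lie in $\{0,1\}$ and are congruent modulo $4$. Hence $\phi(a,b)=N$ and $a+b=d/N$. This gives $d=a^5+b^5$, which is excluded.\fin

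We now transfer this to finite fields. Resultants and the theorem of Bombieri, Masser and Zannier are combined in a similar way in~\cite{BCMOS}.

\begin{lem}\label{lem:count}
Let $\delta\in\cD$ and $T\ge2$. Consider the primes $\ell\equiv1\pmod5$, $\ell\nmid d$, for which there are a prime $\fl\mid\ell$ of $M$ and a point $t\in\Pset^1(\Fset_\fl)$, not a cusp, such that $g_1(t),g_2(t),g_3(t)$ generate a group of order at most $T$. Their number is $O(T^{8/3}\log T)$.
\end{lem}
\pf For $m\in\Zset^3$, put $g^m=g_1^{m_1}g_2^{m_2}g_3^{m_3}$ and $\lvert m\rvert=\max\lvert m_i\rvert$. Looking at divisors, we see that $g^m$ is non-constant for $m\ne0$. So the $g_i$ embed the complement of the cusps in $\mathbf{G}_m^3$ as a curve which lies in no translate of a proper subtorus. By \cite[Th.~2]{BMZ99}, such a curve meets the union of the algebraic subgroups of codimension $2$ in a finite set. In other words, the set $\Sigma$ of non-cuspidal points of $\Pset^1(\overline\Qset)$ at which $g^m=g^{m'}=1$ for two independent vectors $m,m'$ is finite.

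Let $m\neq0$. Clearing the displayed numerators and denominators of the $g_i$ in the equation $g^m=1$ gives a non-zero binary form $P_m$ over $\Zset[\zeta]$. Its degree is $O(\lvert m\rvert)$ and its coefficients are $\exp O(\lvert m\rvert)$ in every embedding. Choose primitive irreducible forms $S_1,\ldots,S_r$ over $\Zset[\zeta]$ whose zeros are the cusps and the points of $\Sigma$. Let $P_m^*$ be obtained from $P_m$ by removing all factors $S_i$. It has coefficients in $\Zset[\zeta]$, by Gauss's lemma.

If $m,m'$ are independent, the resultant $R(m,m')$ of $P_m^*$ and $P_{m'}$ is non-zero by the definition of $\Sigma$. The Mahler measure is multiplicative, and at least $1$ on non-zero forms over $\Zset$. So the product of the Mahler measures of the conjugates of $P^*_m$ is at most the same product for $P_m$. It follows that the norm of $R(m,m')$ is $\exp O(\lvert m\rvert\lvert m'\rvert)$, and has $O(\lvert m\rvert\lvert m'\rvert)$ prime factors.

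Let now $\ell,\fl,t$ be as in the statement. The lattice $\{m:\ g^m(t)=1\}$ has index at most $T$ in $\Zset^3$. By Minkowski's second theorem, it contains independent vectors $m,m'$ with $\lvert m\rvert\lvert m'\rvert\le T^{2/3}$. There are $O(T^2\log T)$ pairs of non-zero vectors satisfying this inequality. If $t$ is a zero of no $S_i$ modulo $\fl$, then $\fl$ divides $R(m,m')$. This case accounts for $O(T^{8/3}\log T)$ primes.

Otherwise, $t$ is the reduction of some $t_0\in\Sigma$ modulo a prime above $\fl$. By Lemma~\ref{lem:torsion}, one of the numbers $\beta=g_i(t_0)$ is not a root of unity. Our prime divides $\beta^k-1$ for some $k\le T$, and this non-zero number has logarithmic height $O(k)$. This case accounts for $O(T^2)$ primes.\fin

Let us say that a prime $\ell$ is \emph{auxiliary for} $p$ if $\ell\equiv1\pmod p$ and $\ell\equiv11\pmod{20}$. We write $\pi_p(x)$ for the number of such primes up to $x$. The two propositions below are proved in \S\ref{s:primes}.

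\begin{prop}\label{prop:classical}
There is $\varepsilon>0$ such that, for all large $x$,
\[
\sum_{x^{0.626}<p\le x^{1-\varepsilon}}\pi_p(x)\log p\ge\varepsilon x.
\]
\end{prop}

\begin{prop}\label{prop:all}
Let $A>0$ and let $x$ be large in terms of $A$. Let $\cE$ be a set of at least $x^{2/3}(\log x)^{-A}$ primes in $(x^{2/3},2x^{2/3}]$. Then at least $x(\log x)^{-A-3}$ primes $\ell\le2x$ are auxiliary for some element of $\cE$.
\end{prop}

{\it Proof of Theorem~\ref{thm:B}.} Fix $\theta$ with $1/2<\theta<1$ and let $x$ be large. Suppose that $\ell\le2x$ is auxiliary for some $p\in\cS_d$ with $p>x^\theta$, and let $(a,b,c)$ be a solution with exponent $p$. By Lemma~\ref{lem:c}, $\ell\nmid dc$, so $(a:b)$ does not reduce to a cusp modulo a prime above $\ell$. By Lemma~\ref{lem:kummer}, for some $\delta\in\cD$, the reductions of the $g_i(a,b)$ lie in the subgroup of order $(\ell-1)/p\le2x^{1-\theta}$. Lemma~\ref{lem:count} shows that the number of such primes $\ell$ is
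\begin{equation}\label{eq:few}
O\bigl(x^{8(1-\theta)/3}\log x\bigr).
\end{equation}
The exponent is less than $1$ as soon as $\theta>5/8$.

Take $\theta=0.626$. By~(\ref{eq:few}), the primes of $\cS_d$ contribute $o(x)$ to the sum in Prop.~\ref{prop:classical}. In its range, $\pi_p(x)\ll x/(p\log x)$ by the Brun--Titchmarsh inequality. Hence $\sum_{p\le x,\,p\notin\cS_d}(\log p)/p\gg\log x$ for all large $x$, and the first assertion follows by partial summation.

Take now $\theta=2/3$. Comparing~(\ref{eq:few}) with Prop.~\ref{prop:all}, we see that for large $x$ the set $\cS_d$ has fewer than $x^{2/3}(\log x)^{-A}$ elements in $(x^{2/3},2x^{2/3}]$. Summing over dyadic intervals gives the second assertion.\fin

\section{Existence of auxiliary primes}\label{s:primes}

This section does not involve equation~(\ref{eq:main}), and its notation is independent of the previous ones. We put $L=\log x$ and write $\varphi$ for Euler's function. The standard sieve results which we use can be found in \cite[Ch.~6 and~17]{IK04}.

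\subsection{Proof of Proposition~\ref{prop:classical}}

We follow Goldfeld's argument~\cite{Gol69}. The sum of $\log(\ell-1)$ over the primes $\ell\le x$ with $\ell\equiv11\pmod{20}$ is $(1+o(1))x/8$. Decompose each $\ell-1$ into primes. The primes $2$ and $5$ and the higher prime powers contribute $o(x)$: use Brun--Titchmarsh for moduli up to $x^{3/4}$ and the trivial bound beyond. Thus
\[
\sum_{p\ge7}\pi_p(x)\log p=(1+o(1))\frac x8 .
\]
By the Bombieri--Vinogradov and Brun--Titchmarsh theorems, the primes $p\le x^{1/2}$ contribute $(1/2+o(1))x/8$.

By a theorem of Iwaniec \cite[Th.~6]{Iwa82}, a reduced class modulo $m=x^s$, with $1/2\le s\le0.63$, contains at most $(8/(6-7s)+o(1))\,x/(\varphi(m)L)$ primes up to $x$. We apply this with $m=20p$. Since
\[
\int_{1/2}^{0.626}\frac{8\,ds}{6-7s}=\frac87\log\frac{2.5}{1.618}<0.4975,
\]
the primes $p>x^{0.626}$ contribute at least $0.002\,x/8$ for large $x$.

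Finally, for $k\le x^{\varepsilon}\le x^{1/2}$, the upper bound sieve shows that there are $O(x/(\varphi(k)L^2))$ primes $p\le x/k$ with $kp+1$ prime. So the primes $p>x^{1-\varepsilon}$ contribute $O(\varepsilon x)$, and it suffices to take $\varepsilon$ small.\fin

\subsection{Proof of Proposition~\ref{prop:all}}

Primes in a fixed class to almost all moduli are also discussed in~\cite{Ch26}, and we claim no novelty for the proposition itself. We deduce it from the following estimate.

Put $W=\exp(L^{0.24})$ and $V=\prod_{q\le W}(1-1/q)$. An integer is \emph{rough} if it has no prime factor $\le W$. Given an integer $J$, fix $0.1<a_1<\dots<a_J<0.2$. Let $\cP_i$ be the set of primes in $[\exp(L^{a_i}),\exp(2L^{a_i})]$ and let $\cP$ be the union of the $\cP_i$. Let $\nu_i(h)$ be the number of primes of $\cP_i$ dividing $h$, and put
\[
V_i=\sum_{q\in\cP_i}\frac1q=\log2+o(1),\qquad
w(h)=\prod_{i=1}^J\frac{2^{1-\nu_i(h)}\nu_i(h)}{V_i}\ll_J1 .
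\]

\begin{thm}[{\cite[\S3, one-sided marked Type II estimate]{OAI26}}]\label{thm:II}
Fix $\eta,D>0$, and let $J$ be large enough in terms of $\eta$ and $D$. Let $H,H'\ge x^\eta$ with $HH'\asymp x$, and let $I\subset[H,2H]$ be an interval. Let $\beta$ be supported on the rough integers of $[H',2H']$, with $\lvert\beta\rvert\le L$. Let $\Phi$ satisfy $\lvert\Phi\rvert\le1$ and $\Phi(qh)=\Phi(h)$ for all $h$ and all $q\in\cP$. Then
\[
\sum_{m\in I}\sum_n\Bigl(1_{m\text{ prime}}-\frac{1_{m\text{ rough}}}{V\log m}\Bigr)\beta(n)\,\Phi(mn-1)\,w(mn-1)\ll xL^{-D},
\]
where the implied constant depends only on the fixed parameters.
\end{thm}
(This is the case $v=0$, $q=1/2$, $C=1$ in the notation of~\cite{OAI26}.)

A small absolute constant $\eta>0$ will be chosen at the end. We take $D=3A+20$ and fix $J$ accordingly. Below, $x$ is large in terms of $A,\eta,J$, and implied constants do not depend on $\eta$ or $J$ unless this is indicated.

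Let $\Phi(h)=1$ if $\gcd(h,20)=10$ and $h$ has a prime factor in $\cE$, and $\Phi(h)=0$ otherwise. This function is allowed in Theorem~\ref{thm:II}. Put $s(n)=\Phi(n-1)w(n-1)$ if $n$ is rough and $x<n\le2x$, and $s(n)=0$ otherwise. Set
\[
Z=\sum_ns(n),\qquad Y=\frac{Z}{VL}.
\]
A prime $\ell$ with $s(\ell)\ne0$ is auxiliary for some element of $\cE$, and $s\ll_J1$. It is therefore enough to prove that $Y\ge xL^{-A-2}$ and that
\begin{equation}\label{eq:goal}
\sum_{\ell\text{ prime}}s(\ell)\ge Y/2 .
\end{equation}

\begin{lem}\label{lem:I}
We have $Y\ge xL^{-A-2}$. For rough $m\le x^{1/4}$,
\begin{equation}\label{eq:I}
\sum_rs(mr)=\frac Zm\bigl(1+O(L^{-10})\bigr).
\end{equation}
For fixed $u\ge8$ and rough $m\le x^{1/8}$,
\begin{equation}\label{eq:sieve}
\sum_{P^-(r)>x^{1/u}}s(mr)=\frac Ym\bigl(e^{-\gamma}u+O(ue^{-u/8})\bigr),
\end{equation}
where $P^-(r)$ is the least prime factor of $r$ and $\gamma$ is Euler's constant.
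\end{lem}
\pf An integer below $2x$ has at most one prime factor $p\in\cE$. For given $p$ and $m$, the conditions $m\mid n$, $n\equiv1\pmod p$ and $n\equiv11\pmod{20}$ define a progression modulo $20pm$ with $\gg x^{1/12}$ terms in $(x,2x]$. Sort these terms according to the product $f$ of the primes of $\cP$ dividing $n-1$, so that $w(n-1)=w(f)$.

If $f$ has more than $\sqrt L$ prime factors, then $w(f)\ll_J(2/3)^{\sqrt L}$. Otherwise $f\le\exp(2L^{0.7})$. In that case we must count the terms $n\equiv1\pmod f$ which avoid the class $0$ modulo each prime $q\le W$, and the class $1$ modulo each $q\in\cP$ not dividing $f$. By the fundamental lemma of the sieve, their number is $\kappa_fx(pm)^{-1}(1+O(e^{-\sqrt L}))$, where $\kappa_f\gg_JV/f$ does not depend on $p$ or $m$.

Let $\kappa$ be the sum of $\kappa_fw(f)$ over these $f$. Those with exactly one prime factor in each $\cP_i$ already give $\kappa\gg_JV\gg L^{-0.24}$. Hence
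\[
\sum_rs(mr)=\bigl(1+O(L^{-10})\bigr)\frac{\kappa x}{m}\sum_{p\in\cE}\frac1p .
\]
This gives~(\ref{eq:I}). For $m=1$ it gives $Z\ge xL^{-A-1}$, hence the bound on $Y$. Formula~(\ref{eq:sieve}) follows from~(\ref{eq:I}), Mertens' theorem and the fundamental lemma, on sieving $r\mapsto s(mr)$ by the primes of $(W,x^{1/u}]$ with level $x^{1/8}$.\fin

For an arithmetic function $g$, put $\langle g\rangle=Y^{-1}\sum_ns(n)g(n)$. Define
\[
t(n)=\frac{\log n}{L},\qquad\vartheta=t\cdot1_{\text{prime}},\qquad
\rho=\frac{1_{\text{rough}}}{VL},\qquad\vartheta_i=\frac{t^i\vartheta}{i!}.
\]
Then $\langle\rho\rangle=1$. On $[1,2x]$ we have $1*\vartheta\le t\le2$. So a Dirichlet convolution of a fixed number of functions $\vartheta_i$, and of at most one function $t^j\rho$, is bounded there. We write $U\approx U'$ for $U=U'+O(\eta)+o(1)$, where the implied constant may depend on the number of factors and on the indices involved.

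\begin{lem}\label{lem:swap}
Let $B$ be a convolution of one or more functions $\vartheta_i$, and let $j\ge0$. Then $\langle(t^j\vartheta)*B\rangle\approx\langle(t^j\rho)*B\rangle$.
\end{lem}
\pf Let $B$ have $k-1$ factors. Each side is a sum over factorizations $n=n_1\cdots n_k$, with weights $\ll g(n_1)\vartheta(n_2)\cdots\vartheta(n_k)$, where $g=\vartheta$ or $g=\rho$. We may suppose that $\eta\le1/(8k)$. We first show that the factorizations with some $n_i\le x^\eta$ contribute $O(\eta)$. By Mertens' estimates,
\begin{equation}\label{eq:mertens}
\sum_{m\le x^\eta}\frac{\vartheta(m)+\rho(m)}{m}\ll\eta .
\end{equation}

Suppose that $g=\rho$ and $i\ge2$. For given $n$ and $n_i$, the sum of the weights over the other variables is $\ll\vartheta(n_i)/(VL)$. We conclude by~(\ref{eq:I}) and~(\ref{eq:mertens}). In the remaining cases, all the variables except possibly $n_i$ are prime. Let $m\le x^{1/8}$ be the product of the variables which are at most $x^{1/(8k)}$. The cofactor $n/m$ has no prime factor below this bound, and the total weight of its factorizations is $O(1)$. We apply~(\ref{eq:sieve}) with $u=8k$ and sum over the variables which make up $m$. The variable $n_i$ gives $O(\eta)$ by~(\ref{eq:mertens}), and each of the others gives $O(1)$.

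It remains to show that
\[
\sum_{\substack{m,n>x^\eta,\ n\text{ rough}\\x<mn\le2x}}t(m)^{j+1}\Bigl(1_{m\text{ prime}}-\frac{1_{m\text{ rough}}}{V\log m}\Bigr)B(n)\,\Phi(mn-1)\,w(mn-1)
\]
is $o(Y)$. Cut both ranges into intervals whose endpoints have ratio $1+L^{-A-5}$. The boxes meeting one of the hyperbolas $mn=x$, $mn=2x$ contain $O(xL^{-A-4})$ pairs in all, and each term is $O_J(1)$. In each of the $O(L^{2A+12})$ other boxes, we remove $t(m)^{j+1}$ by partial summation and apply Theorem~\ref{thm:II}. The total is $o(xL^{-A-2})$.\fin

Lemma~\ref{lem:swap} determines how $s$ is distributed on products of two or more primes. Let $\Delta_k$ be the simplex $t_1+\dots+t_k=1$, $t_i\ge0$, with the measure $dt_1\cdots dt_{k-1}$.

\begin{lem}\label{lem:moments}
For $k\ge2$ and a fixed polynomial $Q$ in $k$ variables,
\[
\frac1Y\sum_{\ell_1,\dots,\ell_k}s(\ell_1\cdots\ell_k)\,\vartheta(\ell_1)\cdots\vartheta(\ell_k)\,Q\bigl(t(\ell_1),\dots,t(\ell_k)\bigr)=\int_{\Delta_k}Q+O_Q(\eta)+o(1).
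\]
\end{lem}
\pf We have $t\rho=\rho*\vartheta$ on squarefree rough integers. There are only $O(x/W)$ other rough integers up to $2x$, and their contribution is $o(1)$. Let $B$ be as in Lemma~\ref{lem:swap}. We obtain
\[
\langle(t^{i+1}\vartheta)*B\rangle\approx\langle(t^{i+1}\rho)*B\rangle
\approx\langle(t^i(\rho*\vartheta))*B\rangle\approx\langle(t^i(\vartheta*\vartheta))*B\rangle .
\]
In the last step we expanded $t^i$ by the binomial formula, using $t(mn)=t(m)+t(n)$, and applied Lemma~\ref{lem:swap} to each term. Dividing by $(i+1)!$ gives
\[
\langle\vartheta_{i+1}*B\rangle\approx\frac1{i+1}\sum_{j=0}^i\langle\vartheta_j*\vartheta_{i-j}*B\rangle .
\]
Let $M_N=\langle\vartheta^{*N}\rangle$. By induction on $i_1+\dots+i_k$, for all $k\ge2$ at once,
\[
\langle\vartheta_{i_1}*\dots*\vartheta_{i_k}\rangle\approx M_N,\qquad N=k+i_1+\dots+i_k .
\]
Now $t=1+o(1)$ on the support of $s$. Hence $M_2\approx\langle\rho*\vartheta\rangle\approx\langle t\rho\rangle\approx1$. For $N\ge2$, the identity $t\vartheta^{*N}=N\vartheta_1*\vartheta^{*(N-1)}$ gives $M_N\approx NM_{N+1}$. So $M_N\approx1/(N-1)!$. This is the integral of $\prod_j t_j^{i_j}/i_j!$ over $\Delta_k$, and the lemma follows by linearity.\fin

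We can now prove~(\ref{eq:goal}). Buchstab's function $\omega_{\mathrm B}$ satisfies
\[
u\,\omega_{\mathrm B}(u)=1+\sum_{2\le k\le u}\frac1{k!}\int_{\Delta_k}\frac{1_{\min t_i\ge1/u}}{t_1\cdots t_k}
\quad\text{and}\quad\omega_{\mathrm B}(u)=e^{-\gamma}+O(e^{-u})
\]
(see \cite[Ch.~III.6]{Ten15}). By~(\ref{eq:sieve}) with $m=1$, we may thus fix an absolute integer $u$ such that the integers $n$ with $P^-(n)>x^{1/u}$ have total weight at least $(u\,\omega_{\mathrm B}(u)-1/10)Y$ for $s$.

Among these integers, the non-squarefree ones have weight $o(Y)$, and the others have at most $u$ prime factors. For $2\le k\le u$, choose a polynomial $Q_k$ which majorizes $1_{\min t_i\ge1/u}/(t_1\cdots t_k)$ on $[0,2]^k$. By the Weierstrass theorem, we can do this in such a way that
\[
\sum_{2\le k\le u}\frac1{k!}\int_{\Delta_k}Q_k\le u\,\omega_{\mathrm B}(u)-1+\frac1{10}.
\]
By Lemma~\ref{lem:moments}, the composite $n$ with $P^-(n)>x^{1/u}$ have weight at most $(u\,\omega_{\mathrm B}(u)-9/10+O(\eta)+o(1))Y$. The implied constant is absolute, because $u$ and the $Q_k$ do not depend on $\eta$. The primes therefore have weight at least $(4/5-O(\eta)-o(1))Y$. Taking $\eta$ small enough gives~(\ref{eq:goal}).\fin

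\section{The case $d=11$ and limitations of the method}

The statement one would like is that $\cS_d$ is finite whenever $d$ is not a sum of two coprime fifth powers. We have not proved it in general. The smallest positive sums of two coprime fifth powers are $1$, $2$ and $31$. For $3\le d\le30$, Theorem~\ref{thm:A} thus gives finiteness except for $d=11$ and $d=22$, where we only obtain the bound of Theorem~\ref{thm:B}.

Both of our arguments stop short for these two values. The primes of $M$ above $11$ are not fixed by complex conjugation, so the Legendre parameter $\mu$ in the proof of Theorem~\ref{thm:A} need not be a unit. The identity $3^5-1=2\cdot11^2$, which underlies a modular obstruction noted in~\cite{BD10}, does produce a curve $G$ of this kind. As for Theorem~\ref{thm:B}, Lemma~\ref{lem:count} bounds the unsuitable auxiliary primes only in total. It cannot prevent all the small auxiliary primes of one particular $p$ from being unsuitable.

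\medskip

\rmk When $d=a^5+b^5$ with $a,b$ coprime, for instance $d=1$, the solution $(a,b,1)$ survives modulo every auxiliary prime. Our method then does not decide whether there are further solutions.

\end{document}
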